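\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\DI}{\mathrm{DI}}
\newcommand{\diag}{\mathrm{diag}}
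\newcommand{\tr}{\mathrm{tr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\inv}{^{-1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}

\begin{document}

\title{Expanding translates of weakly non-planar manifolds and Dirichlet's theorem for matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shah proved that, for any weights, Dirichlet's theorem cannot be improved at almost every point of an analytic curve in $\R^n$ which lies in no affine hyperplane. For manifolds of $m\times n$ matrices the corresponding hypothesis is weak non-planarity. We show that Shah's theorem fails under this hypothesis: almost every point of $\SL_2(\R)$ is Dirichlet improvable. We then find the limit distribution of the expanding translates of every weakly non-planar analytic manifold, for all weights. It is the Haar measure unless the manifold respects a rational complex, symplectic or octonionic structure. This gives a zero--one law for Dirichlet improvability, with an explicit criterion outside the octonionic case. The proof is based on perturbing the diagonal subgroup.
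\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dirichlet's theorem on manifolds of matrices}
Fix $m,n\geq 1$, put $d=m+n$, and write $\R^d=\R^m\oplus\R^n$. A \emph{weight} is a matrix
\[ a=\diag(r_1,\dots,r_m,-s_1,\dots,-s_n) \]
of trace zero with all $r_i,s_j>0$. Let $\cA$ be the set of weights, and let $\lfloor a\rfloor$ be the least of the numbers $r_i,s_j$. For a real matrix $Y\in M_{m,n}$ with rows $Y_i$, consider the system
\begin{equation}\label{eq:system}
|Y_iq+p_i|<\epsilon e^{-r_i}\quad(1\leq i\leq m),\qquad |q_j|<\epsilon e^{s_j}\quad (1\leq j\leq n).
\end{equation}
If $\epsilon>1$, it has a nonzero solution $(p,q)\in\Z^d$ by Minkowski's theorem. We call $Y$ \emph{Dirichlet improvable} for $a$, and write $Y\in\DI(a)$, if there is $\epsilon<1$ such that the system attached to $ta$ has a nonzero integer solution for all large $t$. The classical case is that of equal weights,
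\[ a_0:=\diag(1/m,\dots,1/m,-1/n,\dots,-1/n). \]

The set $\DI(a)$ is Lebesgue null \cite{DS,KW}. For $\min(m,n)=1$, Shah \cite{Shah09,Shah10} proved that it is also null on every analytic curve which lies in no affine hyperplane. Beresnevich, Kleinbock and Margulis \cite{BKM} introduced the following matrix version of this hypothesis, and proved that it implies strong extremality. For $Y\in M_{m,n}$ put
\[ E_Y:=\{(-Yq,q):q\in\R^n\}\subset\R^d. \]

\begin{definition}
Let $\Omega\subset\R^{\ell}$ be open and connected. An analytic map $\varphi:\Omega\to M_{m,n}$ is \emph{weakly non-planar} if for every $m$-dimensional subspace $E\subset\R^d$ there is $x\in\Omega$ with $E_{\varphi(x)}\cap E=0$. Equivalently, $\det(A\varphi+B)\not\equiv0$ for every $n\times d$ matrix $(A\,|\,B)$ of rank $n$.
\end{definition}

\begin{problem}\label{problem}
Let $\varphi$ be analytic and weakly non-planar, and let $a\in\cA$. Is it true that $\varphi(x)\notin\DI(a)$ for almost every $x$? If not, what are the exceptions?
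\end{problem}

\subsection{Main results}
Let $G=\SL_d(\R)$, $\Gamma=\SL_d(\Z)$ and $X=G/\Gamma$, the space of unimodular lattices. Let $\mu_G$ be the invariant probability measure on $X$, and put
\[ u(Y):=\begin{bmatrix}\mathrm{I}_m&Y\\0&\mathrm{I}_n\end{bmatrix}. \]

\begin{definition}
A vector $v$ in a finite dimensional representation of $G$ is \emph{$a$-bounded along $\varphi$} if $\{e^{ta}u(\varphi(x))v:t\geq0\}$ is bounded for each $x\in\Omega$.

A \emph{rational structure} is either a rational $d\times d$ matrix $J$ whose square is a negative scalar, or a nondegenerate alternating form $\omega$ on $\Q^d$. The group $G$ acts on matrices by conjugation and on forms by change of variables. The structure is \emph{split} if $\R^m$ is invariant under $J$, respectively isotropic for $\omega$.
\end{definition}

The group $\Spin(9,1)$ acts on $\R^{16}$ by a half-spin representation. A nonzero $\R$-diagonalizable element of its Lie algebra has two eigenspaces, both of dimension $8$. Such eigenspaces are called \emph{octonionic lines}.

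\begin{definition}
The map $\varphi$ is \emph{exceptional} if one of the following holds.
\begin{enumerate}
\item[(E1)] All the spaces $E_{\varphi(x)}$ are invariant under one rational structure $J$.
\item[(E2)] $m=n\geq2$, and all the $E_{\varphi(x)}$ are Lagrangian for one rational structure $\omega$.
\item[(E3)] $m=n=8$, and all the $E_{\varphi(x)}$ are octonionic lines for one conjugate of $\Spin(9,1)$ which is defined over $\Q$.
\end{enumerate}
\end{definition}

Our answer to Problem \ref{problem} is the following.

\begin{theorem}\label{thm:dirichlet}
Let $\varphi:\Omega\to M_{m,n}$ be analytic and weakly non-planar, and let $a\in\cA$. Then $\varphi\inv(\DI(a))$ is either null or conull in $\Omega$. Moreover:
\begin{enumerate}
\item It is conull if some non-split rational structure is $a$-bounded along $\varphi$.
\item Otherwise it is null, except possibly when $a$ is a multiple of $a_0$ and {\rm(E3)} holds.
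\end{enumerate}
\end{theorem}

\begin{remark}
Write $J=\left[\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right]$ and $\omega=\left[\begin{smallmatrix}A&B\\-B^T&D\end{smallmatrix}\right]$. For equal weights, the condition in (1) says that the image of $\varphi$ lies in one of the rational varieties
\[ YCY+AY-YD=B\quad(C\neq0),\qquad Y^TAY+B^TY-Y^TB+D=0\quad(A\neq0,\ m=n). \]
In the case set aside in (2), the proof gives a criterion in terms of critical lattices (see \S\ref{sec:conclusion}). We have not made that criterion explicit.
\end{remark}

\begin{corollary}\label{cor:example}
For every $l\geq1$ the manifold $\Sp_{2l}(\R)\subset M_{2l,2l}$ is weakly non-planar, and every matrix in it with no integer entry belongs to $\DI(a_0)$. In particular, this holds for $\SL_2(\R)\subset M_{2,2}$.
\end{corollary}

The dynamical results behind Theorem \ref{thm:dirichlet} are the next two theorems. The first allows arbitrary sequences of weights.

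\begin{theorem}\label{thm:equidistribution}
Let $\varphi$ be analytic, weakly non-planar and not exceptional. Let $a_k\in\cA$, $k\geq 1$, satisfy $\lfloor a_k\rfloor\to\infty$. Then for all $f\in C_c(X)$ and $\rho\in L^1(\Omega)$,
\[ \lim_{k\to\infty}\int_\Omega f(e^{a_k}u(\varphi(x))\Gamma)\rho(x)\dd x=\int_X f\dd\mu_G\int_\Omega\rho\dd x. \]
Consequently, for almost every $x$ and every $\epsilon<1$, there are infinitely many $k$ for which the system \eqref{eq:system} attached to $\varphi(x)$ and $a_k$ has no nonzero integer solution.
\end{theorem}

No map is exceptional if $m\neq n$ and one of $m,n$ is odd. In these dimensions Shah's theorem therefore extends to all weakly non-planar analytic manifolds.

\begin{theorem}\label{thm:limit}
Let $\varphi$ be analytic and weakly non-planar, and let $a\in\cA$. There is a subgroup $H\subset G$, defined over $\Q$ and conjugate in $\GL_d(\R)$ to one of
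\begin{equation}\label{eq:list}
\SL_d(\R),\quad \SL_{d/2}(\C),\quad \SL_{d/4}(\HH),\quad \Sp_d(\R),\quad \Sp_{d/2}(\C),\quad \Spin(9,1),
\end{equation}
with the following properties. For every $x$, the cosets $e^{ta}u(\varphi(x))H$ converge in $G/H$ to a coset $c(x)H$ as $t\to\infty$. For all $f\in C_c(X)$ and $\rho\in L^1(\Omega)$,
\[ \lim_{t\to\infty}\int_\Omega f(e^{ta}u(\varphi(x))\Gamma)\rho(x)\dd x=\int_\Omega\int_X f(c(x)\Lambda)\dd\mu_H(\Lambda)\,\rho(x)\dd x, \]
where $\mu_H$ is the $H$-invariant probability measure on $H\Gamma/\Gamma$.
\end{theorem}

\subsection{Related results}
Quantitative non-divergence treats the system \eqref{eq:system} on manifolds when $\epsilon$ is small; see Kleinbock and Weiss \cite{KW}. The use of equidistribution to reach every $\epsilon<1$ on a curve is due to Shah \cite{Shah09,Shah10}. For $\min(m,n)=1$, Shah and P.~Yang \cite{SY22} extended the weighted result to smooth curves.

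For matrices and equal weights, sufficient conditions were found by L.~Yang \cite{Yang16} and by Shah and L.~Yang \cite{SY20}. The closest earlier work is that of P.~Yang \cite{PYang}. For a general algebraic diagonal flow he identified two families of obstructions in the associated flag variety: weakly unstable Schubert varieties and partial flag subvarieties. He deduced that $\DI(a_0)$ is null on analytic curves which avoid both families. Solan and Wieser \cite{SW} proved Birkhoff genericity under the same hypotheses.

Weak non-planarity excludes the first family but not the second. We determine which obstructions of the second kind can occur, for all weights at once, and what they do to Dirichlet's theorem. As far as we know, Corollary \ref{cor:example} gives the first weakly non-planar manifolds on which almost every point is Dirichlet improvable.

\subsection{Outline of the proof}
We begin with Shah's scheme \cite{Shah09}. Limit measures of translates are probability measures invariant under a unipotent flow. By Ratner's theorem and linearization, any failure of equidistribution comes from a rational subgroup $L$ whose Lie algebra defines an $a$-bounded vector $p_L$. The method of optimal one-parameter subgroups \cite{Kempf}, brought to this subject by P.~Yang \cite{PYang}, shows that $L$ is semisimple.

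The main difficulty is that, for unequal weights, the tangent vector of the manifold gives information only about the fastest block of the matrix. We overcome it with the \emph{perturbation of the diagonal subgroup}, introduced by L.~Yang \cite[\S4]{Yang17} for curves in $(\mathrm{SO}(n,1))^k$. There, the neutral component of a bounded vector is fixed by the fastest part of the tangent vector. This allows one to slow down the fastest factors without losing boundedness, until all speeds agree.

In that setting the tangent vector lies in an $\mathfrak{sl}_2$-triple whose semisimple element is diagonal and independent of the point. For matrices this is false, because the fastest block of the tangent vector rotates and need not have full rank.We obtain a fixed diagonal direction from a Casimir element of the whole stabilizer instead. It follows that $p_L$ is $a_0$-bounded. For equal weights, a short computation then shows that $L$ is transitive on $\R^d\setminus\{0\}$, and this leads to the list \eqref{eq:list}.

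Finally, the limit measures live on a family of closed orbits $c(x)H\Gamma/\Gamma$. Dirichlet's theorem can be improved when these orbits miss the critical lattices of the cube. By Haj\'os's theorem, a critical lattice in the orbit forces certain numbers attached to $c(x)$ to be rational. In the non-split case one of these numbers is a nonconstant function of $x$.

\subsection{Organization of the paper}
In \S\ref{sec:invariance} we prove unipotent invariance and non-divergence, assuming a basic lemma. In \S\ref{sec:ratner} we derive the linear condition. In \S\ref{sec:basic} we prove the basic lemma and perturb the diagonal subgroup. In \S\ref{sec:transitive} we classify the subgroups that arise and compare their orbits with the critical lattices. The theorems are proved in \S\ref{sec:conclusion}.

\begin{notation}
From now on $\varphi$ is analytic and weakly non-planar. Representations are real and finite dimensional, and $\fg=\mathfrak{sl}_d(\R)$. We identify $M_{m,n}$ with the Lie algebra of $u(M_{m,n})$. A statement holds for \emph{generic} $x$ if it holds outside a proper analytic subset of $\Omega$. Lebesgue measure is denoted by $|\cdot|$.
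\end{notation}

\section{Unipotent invariance and non-divergence of limit measures}\label{sec:invariance}

\subsection{Preliminaries}
Call $b\in\fg$ \emph{hyperbolic} if it is diagonalizable over $\R$. For a representation $V$, let $V^\lambda(b)$ be the $\lambda$-eigenspace of $b$, and let $V^{\leq\lambda}(b)$, $V^{<\lambda}(b)$, $V^{\geq\lambda}(b)$ be the corresponding sums of eigenspaces. For $v\neq0$ put
\[ \wt(v,b):=\min\{\lambda:v\in V^{\leq\lambda}(b)\}. \]
Thus a nonzero $v$ is $a$-bounded along $\varphi$ exactly when $\wt(u(\varphi(x))v,a)\leq0$ for all $x$. By analyticity, it is enough to check this on a set of positive measure.

Let $U^-(b)=\{g\in G:e^{tb}ge^{-tb}\to 1\text{ as }t\to\infty\}$. If $u^-\in U^-(b)$ and $v\in V^{\leq\lambda}(b)$, then $u^-v-v\in V^{<\lambda}(b)$. The \emph{flag} of $b$ is the indexed family of subspaces $(\R^d)^{\leq\lambda}(b)$. Two hyperbolic elements with the same flag are conjugate under $U^-(b)$, so $\wt(v,b)$ depends only on $v$ and the flag of $b$. Note also that $\wt(gv,\Ad(g)b)=\wt(v,b)$, and that $u(Y)E_Y=\R^n$.

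\begin{lemma}\label{lem:nonplanar}
\begin{enumerate}
\item For nonzero $y\in\R^m$ and $q\in\R^n$, the function $y^T\varphi q$ is not constant.
\item Let $0\neq E\subsetneq\R^d$ be a subspace with Pl\"ucker vector $w\in\bigwedge^{\dim E}\R^d$, and let $a\in\cA$. Then $\wt(u(\varphi(x))w,a)>0$ for generic $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $y^T\varphi q\equiv\kappa$, then the $m$-dimensional space $\{(p,\beta q):\beta\in\R,\ y^Tp=-\kappa\beta\}$ contains the nonzero vector $(-\varphi(x)q,q)\in E_{\varphi(x)}$ for every $x$. This contradicts weak non-planarity.

(2) Choose an $m$-dimensional space $E'$ which contains $E$ or is contained in $E$. For generic $x$ we have $u(\varphi(x))E'\cap\R^n=0$.

If $\dim E\leq m$, then $u(\varphi(x))E$ projects injectively to $\R^m$. So it has a nonzero Pl\"ucker coordinate whose indices all lie in $\{1,\dots,m\}$.

If $\dim E>m$, then $u(\varphi(x))E$ projects onto $\R^m$. So it has a nonzero Pl\"ucker coordinate whose indices are $1,\dots,m$ together with a proper subset of the others.

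In both cases $a$ acts on that coordinate with a positive eigenvalue.
\end{proof}

The following standard fibering argument will reduce our theorems to the case of curves.

\begin{lemma}\label{lem:fibering}
There is a polynomial map $\sigma:\R\to\R^\ell$ with $\sigma(0)=0$ such that, for generic $x$, the curve $\tau\mapsto\varphi(x+\sigma(\tau))$, defined near $\tau=0$, is weakly non-planar.
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_N$ be a basis of the span of $1$ and the minors of $\varphi$. Choose points $x_j$ with $\det(f_i(x_j))\neq0$, and a polynomial path $\sigma_0:[0,1]\to\Omega$ passing very close to all of them. The functions $f_i\circ\sigma_0$ are linearly independent, so their Wronskian is nonzero at some $\tau_0$. Put $\sigma(\tau)=\sigma_0(\tau_0+\tau)-\sigma_0(\tau_0)$.

The Wronskian at $\tau=0$ of the functions $f_i(x+\sigma(\tau))$ is analytic in $x$ and nonzero at $x=\sigma_0(\tau_0)$. Wherever it is nonzero, no nontrivial combination of the $f_i$ vanishes on the curve. Each $\det(A\varphi+B)$ is such a combination.
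\end{proof}

\subsection{Unipotent invariance of limit measures}\label{subsec:invariance}
Until the end of \S\ref{sec:ratner}, let $\Omega$ be an interval. Fix $a_k\in\cA$ with $\lfloor a_k\rfloor\to\infty$, and write $r_i^{(k)},s_j^{(k)}$ for the entries of $a_k$. Let $\theta_k=\max_{i,j}(r_i^{(k)}+s_j^{(k)})$. After passing to a subsequence, the limits
\[ \kappa_{ij}=\lim_k\exp\big(r_i^{(k)}+s_j^{(k)}-\theta_k\big) \]
exist, and one of them equals $1$.

By Lemma \ref{lem:nonplanar}(1), the matrix $Z(x)=(\kappa_{ij}\varphi_{ij}'(x))$ is not identically zero. Its rank is constant and positive off a discrete set. Near a point $x_0$ outside that set, Gaussian elimination gives an analytic block diagonal $z(x)\in G$ with
\[ \Ad(z(x))Z(x)=Z_0:=Z(x_0). \]
This twisting is due to Shah. Put
\[ W:=\{u(\eta Z_0):\eta\in\R\},\qquad \psi_k(x):=z(x)e^{a_k}u(\varphi(x)). \]

A function $f$ is \emph{$(C_0,\alpha)$-good} on an interval if, for each subinterval $I'$ and each $\epsilon>0$,
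\[ |\{x\in I':|f(x)|<\epsilon\}|\leq C_0\big(\epsilon/\sup\nolimits_{I'}|f|\big)^\alpha|I'|. \]
We use maximum norms on the exterior powers of $\R^d$ and $\fg$. For $v$ in one of these spaces, the coordinates of $\psi_k(x)v$ lie in a finite dimensional space of analytic functions which is independent of $k$ and $v$. By \cite[Proposition 3.4]{KM}, all members of this space are $(C_0,\alpha)$-good on a neighborhood of $x_0$, for some $C_0,\alpha>0$. The same is then true of maxima of their absolute values.

Fix a compact interval $I$ centered at $x_0$ whose $3^d$-fold dilate lies in this neighborhood. Define measures $\nu_k$ on $I\times X$ by
\[ \int F\dd\nu_k=\int_I F(x,\psi_k(x)\Gamma)\dd x. \]

\begin{proposition}\label{prop:invariance}
Every weak-$*$ limit of $(\nu_k)$ is invariant under the action of $W$ on the second coordinate.
\end{proposition}

\begin{proof}
Fix $\eta\in\R$ and put $x'=x+\eta e^{-\theta_k}$. By Taylor's formula, uniformly for $x\in I$,
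\[ e^{a_k}u(\varphi(x'))=u(\eta Z(x)+o(1))\,e^{a_k}u(\varphi(x)). \]
Hence $\psi_k(x')=g_k(x)u(\eta Z_0)\psi_k(x)$, where $g_k(x)\to1$ uniformly. A function $F\in C_c(I\times X)$ is uniformly continuous, and shifting $I$ by $\eta e^{-\theta_k}$ changes it by a set of measure $o(1)$. So $F$ and $F(\cdot,u(\eta Z_0)\,\cdot)$ have the same integral against $\nu_k$, up to $o(1)$.
\end{proof}

\subsection{Non-divergence of limit measures}
The next lemma is proved in \S\ref{sec:basic}, for $\Omega$ of any dimension.

\begin{lemma}[Basic Lemma]\label{lem:basic}
If $v\neq0$ is $a$-bounded along $\varphi$ for some $a\in\cA$, then $\wt(v,b)\geq0$ for every hyperbolic $b\in\fg$.
\end{lemma}

\begin{lemma}\label{lem:sequences}
Let $V$ be a representation of $G$.
\begin{enumerate}
\item There is $\kappa>0$ such that $\sup_{x\in I}\|\psi_k(x)v\|\geq\kappa\|v\|$ for all $k$ and all $v\in V$.
\item Suppose that $\sup_{x\in I}\|\psi_k(x)v\|$ is bounded along a subsequence. Then $v$ is $a$-bounded along $\varphi$ for some $a\in\cA$. If all the $a_k$ are multiples of one weight, then $a$ can be taken to be that weight.
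\end{enumerate}
\end{lemma}

\begin{proof}
Since $z(I)$ is compact, we may ignore $z$. For $v\in V$, let $\Sigma(v)$ be the set of weights $\chi$ of the diagonal subalgebra for which the $\chi$-component of $u(\varphi(x))v$ is not identically zero.

(1) Otherwise, along a subsequence, there are unit vectors $v_k\to v$ such that $e^{a_k}u(\varphi(x))v_k\to0$ on $I$. Then $\chi(a_k)\to-\infty$ for every $\chi\in\Sigma(v)$. For a large $k$ in the subsequence, we get $\wt(u(\varphi(x))v,a_k)<0$ for all $x$. This contradicts Lemma \ref{lem:basic}.

(2) Along the subsequence, $\chi(a_k)$ is bounded above for each $\chi\in\Sigma(v)$. This already proves the last assertion. In general, refine the subsequence so that each $\chi(a_k)$ is either bounded or tends to $-\infty$. Then $a_k$ stays at bounded distance from the common kernel of the $\chi$ of the first kind. For large $k$, the nearest point $a$ of this kernel lies in $\cA$ and satisfies $\chi(a)\leq0$ for all $\chi\in\Sigma(v)$.
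\end{proof}

\begin{proposition}\label{prop:nondivergence}
For every $\epsilon>0$ there is a compact set $K\subset X$ with $\nu_k(I\times K)\geq(1-\epsilon)|I|$ for all $k$.
\end{proposition}

\begin{proof}
Let $w$ be a nonzero integral decomposable vector in some $\bigwedge^j\R^d$. The function $\|\psi_k(x)w\|$ is $(C_0,\alpha)$-good on the dilate of $I$. By Lemma \ref{lem:sequences}(1), its supremum on $I$ is at least a constant $\kappa>0$ independent of $k$ and $w$.

Under these two conditions, \cite[Theorem 5.2]{KM} states that the set of $x\in I$ for which $\psi_k(x)\Z^d$ has a nonzero vector shorter than $\delta$ has measure $O((\delta/\kappa)^\alpha|I|)$. Mahler's criterion finishes the proof.
\end{proof}

Thus every weak-$*$ limit of $(\nu_k)$ can be written as
\begin{equation}\label{eq:disintegration}
\nu=\int_I\delta_x\times\nu_x\dd x,
\end{equation}
where almost every $\nu_x$ is a $W$-invariant probability measure on $X$.

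\section{Ratner's theorem and the linearization technique}\label{sec:ratner}

\begin{definition}
Let $\cH$ be the set of closed connected subgroups $L\subset G$ such that $L\cap\Gamma$ is a lattice in $L$, and some nontrivial unipotent one-parameter subgroup of $L$ acts ergodically on $L\Gamma/\Gamma$. Let $\mu_L$ be the invariant probability measure on this orbit. Put
\[ N(L)=\{g\in G:g\inv Wg\subset L\},\qquad N^*(L)=N(L)\setminus\bigcup_{L'\in\cH,\ L'\subsetneq L}N(L'). \]
\end{definition}

The set $\cH$ is countable, contains $G$, and is stable under conjugation by $\Gamma$. By \cite[Proposition 3.2]{Shah91}, each $L\in\cH$ is the identity component of the group of real points of a $\Q$-group with unipotent radical. This $\Q$-group is the smallest one containing the unipotent elements of $L$.

Let $\fl$ be the Lie algebra of $L$, and let $p_L\in\bigwedge^{\dim L}\fg$ be a primitive integral Pl\"ucker vector of $\fl$. Then $\Gamma p_L$ is discrete, and
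\[ N(L)=\{g:Z_0\wedge gp_L=0\}. \]
Let $\pi:G\to X$ be the quotient map. The sets $\pi(N^*(L))$ cover $X$. We use two known results.

\begin{theorem}[{\cite{Ratner}; see \cite[Theorem 2.2]{MS}}]\label{thm:ratner}
Let $\lambda$ be a finite $W$-invariant measure on $X$, and let $L\in\cH$. Almost every ergodic component of the restriction of $\lambda$ to $\pi(N^*(L))$ has the form $g\mu_L$ with $g\in N(L)$.
\end{theorem}

\begin{proposition}[{\cite{DM}; see \cite[Proposition 3.2]{MS}}]\label{prop:unique}
Let $K\subset N^*(L)$ and $\mathcal{D}\subset\{w:Z_0\wedge w=0\}$ be compact. There are open neighborhoods $\mathcal{O}_0$ of $\pi(K)$ and $\Phi$ of $\mathcal{D}$ such that, whenever $g\Gamma\in\mathcal{O}_0$, the set $g\Gamma p_L\cap\Phi$ has at most one element up to sign.
\end{proposition}

\begin{proposition}\label{prop:linear}
Let $\nu$ be a limit of $(\nu_k)$, and suppose that $\nu(I\times\pi(N^*(L)))>0$. Then there are a $\Gamma$-conjugate $L'$ of $L$ and a weight $a\in\cA$ such that $p_{L'}$ is $a$-bounded along $\varphi$. If all the $a_k$ are multiples of one weight, then $a$ can be taken to be that weight.
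\end{proposition}

\begin{proof}
We follow the usual linearization argument. Pass to a subsequence with $\nu_k\to\nu$. Choose a compact $K\subset N^*(L)$ and $\epsilon>0$ with $\nu(I\times\pi(K))>\epsilon|I|$. Choose $R>\sup_{g\in K}\|gp_L\|$, and $M>1$ with $2C_0M^{-\alpha}\leq\epsilon$. Apply Proposition \ref{prop:unique} to
\[ \mathcal{D}=\{w:Z_0\wedge w=0,\ \|w\|\leq MR\}. \]
For small $\delta>0$, the function $\beta(w)=\max(\|w\|/R,\|Z_0\wedge w\|/\delta)$ satisfies $\{\beta\leq M\}\subset\Phi$. The set
\[ \mathcal{O}=\mathcal{O}_0\cap\pi(\{g:\beta(gp_L)<1\}) \]
is an open neighborhood of $\pi(K)$. Hence $S_k=\{x\in I:\psi_k(x)\Gamma\in\mathcal{O}\}$ has measure greater than $\epsilon|I|$ for all large $k$.

We claim that for such $k$ there is $w_k\in\Gamma p_L$ with $\beta(\psi_k(x)w_k)<M$ on all of $I$. Suppose not. For $x\in S_k$, choose $w\in\Gamma p_L$ with $\beta(\psi_k(x)w)<1$. Let $I_x$ be the component containing $x$ of the set $\{x'\in I:\beta(\psi_k(x')w)<M\}$. The supremum of $\beta(\psi_k(\cdot)w)$ on $I_x$ is $M$. By Proposition \ref{prop:unique}, this function is less than $1$ on $S_k\cap I_x$. It is $(C_0,\alpha)$-good, so
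\[ |S_k\cap I_x|\leq C_0M^{-\alpha}|I_x|. \]
Every compact subset of $S_k$ is covered by finitely many $I_x$ with multiplicity at most two. Therefore $|S_k|\leq\epsilon|I|$, a contradiction. This proves the claim.

By Lemma \ref{lem:sequences}(1), the vectors $w_k$ are bounded. Along a subsequence they are therefore equal to one vector $\gamma p_L=\pm p_{\gamma L\gamma\inv}$. Now apply Lemma \ref{lem:sequences}(2).
\end{proof}

\section{Basic lemmas}\label{sec:basic}

In this section and the next, $\Omega$ has any dimension. The first two proofs adapt arguments of Kempf \cite{Kempf}, used in this context in \cite{PYang}.

\begin{proof}[Proof of Lemma \ref{lem:basic}]
Suppose that $\wt(v,b)<0$ for some $b$. Put $|b|^2=\tr(b^2)$. The function $\wt(v,\cdot)$ attains its minimum on the hyperbolic elements of norm one. Indeed, for diagonal $b$ we have $\wt(v,\Ad(g\inv)b)=\wt(gv,b)$. The right side is continuous in $b$, and depends on $g$ only through the set of weights occurring in $gv$. Let the minimum be $-\kappa<0$, attained at $\delta$.

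Let $E_1\subsetneq\dots\subsetneq E_l$ be the nonzero proper subspaces in the flag of $\delta$, with Pl\"ucker vectors $w_1,\dots,w_l$. By Lemma \ref{lem:nonplanar}(2), we can choose $x$ such that $b=\Ad(u(\varphi(x))\inv)a$ satisfies $\wt(w_j,b)>0$ for all $j$. By hypothesis, $\wt(v,b)\leq0$.

Any two flags are split by a common basis. So we may replace $\delta$ and $b$ by elements with the same flags which are both diagonal in this basis. For small $\epsilon>0$,
\[ -\kappa|\delta+\epsilon b|\leq\wt(v,\delta+\epsilon b)\leq\wt(v,\delta)+\epsilon\,\wt(v,b)\leq-\kappa. \]
Thus $|\delta+\epsilon b|\geq1$, which gives $\tr(\delta b)\geq0$.

On the other hand, $\delta$ is a scalar matrix minus $\sum_jc_jP_j$, where $c_j>0$ and $P_j$ is the coordinate projection onto $E_j$. Hence
\[ \tr(\delta b)=-\sum_jc_j\tr(b|_{E_j})=-\sum_jc_j\wt(w_j,b)<0, \]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:conjugate}
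Let $v\in V$ be $a$-bounded along $\varphi$. For every $x$ there is $u^-\in U^-(a)$ such that $u^-u(\varphi(x))v$ equals the $V^0(a)$-component of $u(\varphi(x))v$.
\end{lemma}

\begin{proof}
Put $y=u(\varphi(x))v$. Its $V^0(a)$-component is $\xi=\lim_{t\to\infty}e^{ta}y$.

We first show that $\xi\in Gv$. If not, then $G\xi$ lies in the frontier of the semialgebraic set $Gv$. So its Zariski closure $\mathcal{Z}$ has dimension less than $\dim Gv$, and $v\notin\mathcal{Z}$. For large $N$, the polynomials of degree at most $N$ vanishing on $\mathcal{Z}$ form a representation $\mathcal{P}$ of $G$ with common zero set $\mathcal{Z}$. The evaluation map $\Psi:V\to\mathcal{P}^*$ is continuous and equivariant. So $\Psi(v)$ is nonzero and $a$-bounded along $\varphi$, while
\[ e^{ta}u(\varphi(x))\Psi(v)\to\Psi(\xi)=0. \]
This contradicts Lemma \ref{lem:basic}.

The orbit $G\xi$ is an embedded submanifold of $V$. So for large $t$ we can write $e^{ta}y=e^{b_1}e^{b_2}\xi$ with $b_1\in\fg^{<0}(a)$ and $b_2\in\fg^{\geq0}(a)$. The vector $e^{b_2}\xi=e^{-b_1}e^{ta}y$ lies in both $V^{\geq0}(a)$ and $\xi+V^{<0}(a)$, so it equals $\xi$. Hence $y=e^{-ta}e^{b_1}e^{ta}\xi\in U^-(a)\xi$.
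\end{proof}

A general form of the last step is in \cite{BMRT}.

\begin{lemma}\label{lem:irreducible}
Let $L\in\cH$, and suppose that $p_L$ is $a$-bounded along $\varphi$. Then $\fl$ is semisimple. The Lie algebra $\ff$ of the stabilizer of $p_L$ is reductive and acts irreducibly on $\R^d$. The trace form is nondegenerate on $\ff$.
\end{lemma}

\begin{proof}
The radical $\mathfrak{r}$ of $\fl$ consists of nilpotent matrices. Suppose that $\mathfrak{r}\neq0$. Choose a hyperbolic $b$ whose flag consists of the $\fl$-invariant spaces $\{y\in\R^d:\mathfrak{r}^iy=0\}$. Then $\fl\subset\fg^{\leq0}(b)$ and $\mathfrak{r}\subset\fg^{<0}(b)$, so $\wt(p_L,b)<0$. This contradicts Lemma \ref{lem:basic}.

Thus $\fl$ is semisimple, and $\ff$ is the direct sum of $\fl$ and its centralizer in $\fg$. This is the Lie algebra of a reductive algebraic subgroup, so the trace form is nondegenerate on it. The isotypic components of $\fl$ in $\R^d$ are $\ff$-invariant and $\ff$-irreducible.

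Suppose that there are at least two components $E_i$, with Pl\"ucker vectors $w_i$. For generic $x$, Lemma \ref{lem:conjugate} gives $c\in U^-(a)u(\varphi(x))$ with $b=\Ad(c\inv)a\in\ff$. By Lemma \ref{lem:nonplanar}(2),
\[ \tr(b|_{E_i})=\wt(w_i,b)=\wt(u(\varphi(x))w_i,a)>0\quad\text{for every }i. \]
This is impossible, since $\tr(b)=0$.
\end{proof}

We can now perturb the diagonal subgroup. The plan of the next proof is that of \cite[\S4]{Yang17}.

\begin{lemma}\label{lem:perturb}
Let $L\in\cH$, and suppose that $p_L$ is $a$-bounded along $\varphi$. If $a$ is not a multiple of $a_0$, then $p_L$ is $a'$-bounded along $\varphi$ for some $a'\in\cA$ with fewer distinct eigenvalues than $a$.
\end{lemma}

\begin{proof}
Let $r=\max r_i$, $s=\max s_j$ and $\theta=r+s$. Let $E_+$ and $E_-$ be the eigenspaces of $a$ in $\R^d$ for the eigenvalues $r$ and $-s$. The largest eigenvalue of $a$ on $\fg$ is $\theta$, with eigenspace $\mathrm{Hom}(E_-,E_+)$.

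Let $h$ be the diagonal matrix which equals $1/\dim E_+$ on $E_+$, equals $-1/\dim E_-$ on $E_-$, and vanishes on the other eigenspaces of $a$. Let $V=\bigwedge^{\dim L}\fg$, and let $\xi(x)$ be the $V^0(a)$-component of $u(\varphi(x))p_L$.

\begin{claim}
For generic $x$ we have $h\xi(x)=0$.
\end{claim}

\begin{proof}[Proof of the claim]
By Lemma \ref{lem:conjugate}, the stabilizer $\ff'\subset\fg$ of $\xi(x)$ is conjugate to $\ff$. It contains $a$, so it is the sum of its eigenspaces $\ff'_\lambda$ under $a$.

Let $\partial$ be a partial derivative on $\Omega$. Since $u(\varphi(x))p_L$ stays in $V^{\leq0}(a)$, so does its derivative $(\partial\varphi(x))\,u(\varphi(x))p_L$. The $V^\theta(a)$-component of this derivative is $Z\xi(x)$, where $Z$ is the $\mathrm{Hom}(E_-,E_+)$-block of $\partial\varphi(x)$. Hence $Z\in\ff'_\theta$. By Lemma \ref{lem:nonplanar}(1), we can choose $\partial$ so that $Z\neq0$ for generic $x$. Thus $N:=\dim\ff'_\theta>0$.

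The trace form pairs $\ff'_\theta$ and $\ff'_{-\theta}$ perfectly. Choose dual bases $Z_i$ and $Z_i^*$ of these spaces, and put
\[ h':=\sum_{i=1}^N[Z_i,Z_i^*]\in\ff'_0. \]
This element commutes with $\ff'_0$, because the trace form is invariant. It acts as $\sum Z_iZ_i^*$ on $E_+$, as $-\sum Z_i^*Z_i$ on $E_-$, and as zero on the other eigenspaces of $a$. Its traces on $E_+$ and $E_-$ are therefore $N$ and $-N$.

The spaces $E_\pm$ are irreducible under $\ff'_0$. Indeed, let $E\subset E_+$ be a nonzero $\ff'_0$-submodule. By the Poincar\'e--Birkhoff--Witt theorem, the $\ff'$-module generated by $E$ meets $E_+$ exactly in $E$. That module is $\R^d$, by Lemma \ref{lem:irreducible}. The argument for $E_-$ is the same.

By Schur's lemma, the restriction of $h'$ to $E_\pm$ generates a field. So it is semisimple, and all its eigenvalues have real part $\pm N/\dim E_\pm$. Thus $h'=Nh+h''$, where $h''$ commutes with $h$ and is semisimple with purely imaginary eigenvalues. On $V$, the elements $h$ and $h''$ again commute and are semisimple, with real and purely imaginary eigenvalues respectively. So $h'\xi(x)=0$ implies $h\xi(x)=0$.
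\end{proof}

Since $a$ is not a multiple of $a_0$, the $r_i$ are not all equal or the $s_j$ are not all equal. Let $\epsilon>0$ be the least number for which $r-\epsilon/\dim E_+$ reaches the next smaller value among the $r_i$, or $s-\epsilon/\dim E_-$ reaches the next smaller value among the $s_j$. Put $a'=a-\epsilon h$.

In a block whose entries were not all equal, the new $r_i$ or $s_j$ are positive. In a block whose entries were all equal, they remain equal, and they are positive because $\tr(a')=0$. So $a'\in\cA$, and $a'$ has fewer distinct eigenvalues than $a$.

No strict inequality between diagonal entries is reversed in passing from $a$ to $a'$. Hence $U^-(a)$ preserves $V^{\leq0}(a')$. By the claim, $\xi(x)\in V^0(a')$ for generic $x$. For such $x$, Lemma \ref{lem:conjugate} gives
\[ u(\varphi(x))p_L\in U^-(a)\xi(x)\subset V^{\leq0}(a'). \]
By continuity this inclusion in $V^{\leq0}(a')$ holds for all $x$.
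\end{proof}

Repeated application of the lemma gives the following.

\begin{corollary}\label{cor:perturb}
Let $L\in\cH$. If $p_L$ is $a$-bounded along $\varphi$ for some $a\in\cA$, then it is $a_0$-bounded along $\varphi$.
\end{corollary}

\section{Transitive subgroups with closed orbits}\label{sec:transitive}

\subsection{Classification of the obstructions}
We use the classification of transitive linear groups, which goes back to Tits, in the following form.

\begin{theorem}[see \cite{Kramer}]\label{thm:transitive}
A connected semisimple subgroup of $\SL_d(\R)$ without compact factors which is transitive on $\R^d\setminus\{0\}$ is conjugate in $\GL_d(\R)$ to one of the groups \eqref{eq:list}.
\end{theorem}

The commutant in $\mathrm{End}(\R^d)$ is $\C$ for $\SL_{d/2}(\C)$ and $\Sp_{d/2}(\C)$, is $\HH$ for $\SL_{d/4}(\HH)$, and is $\R$ for the other three groups. Each of the six groups is the full group of real points of a semisimple algebraic subgroup of $\SL_d$.

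\begin{proposition}\label{prop:classification}
Let $H\in\cH$ have Lie algebra $\fh$, and suppose that $p_H$ is $a$-bounded along $\varphi$.
\begin{enumerate}
\item $H$ is conjugate to one of the groups \eqref{eq:list}. Every hyperbolic element of $\fg$ which annihilates $p_H$ lies in $\fh$.
\item For every $x$ there is $c(x)\in U^-(a)u(\varphi(x))$ with $\Ad(c(x)\inv)a\in\fh$.
\item If $H\neq G$, then $\varphi$ is exceptional. If $H$ is conjugate to $\Spin(9,1)$, then {\rm(E3)} holds and $a$ is a multiple of $a_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F$ be the identity component of the stabilizer of $p_H$, with Lie algebra $\ff$. By Corollary \ref{cor:perturb}, $p_H$ is $a_0$-bounded. So Lemma \ref{lem:conjugate} gives, for each $x$, an element $c_0(x)\in U^-(a_0)u(\varphi(x))$ with $\Ad(c_0(x)\inv)a_0\in\ff$. The negative eigenspace of this element is $E_{\varphi(x)}$.

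Every hyperbolic element of $\ff$ is $F$-conjugate into a fixed maximal split abelian subalgebra. That subalgebra has only finitely many elements with the spectrum of $a_0$. Hence the spaces $E_{\varphi(x)}$ lie in finitely many $F$-orbits in the Grassmannian. These orbits are compact, since their stabilizers contain parabolic subgroups. As $\Omega$ is connected, only one orbit occurs.

Fix $x_0\in\Omega$ and put $c=c_0(x_0)$. Decompose $\Ad(c)\ff=\ff_-\oplus\ff_0\oplus\ff_+$ under $a_0$, with
\[ \ff_+\subset\mathrm{Hom}(\R^n,\R^m),\qquad \ff_-\subset\mathrm{Hom}(\R^m,\R^n). \]
We have $cE_{\varphi(x_0)}=\R^n$. For $x$ near $x_0$, the space $cE_{\varphi(x)}$ is therefore the graph of an element of $\ff_+$.

It follows that
\begin{equation}\label{eq:onto}
\ff_+q=\R^m\quad\text{for every }q\in\R^n\setminus\{0\}.
\end{equation}
Indeed, suppose that $\ff_+q$ lies in a hyperplane $E\subset\R^m$. Then the $m$-dimensional space $c\inv(E\oplus\R q)$ meets $E_{\varphi(x)}$ nontrivially for all $x$ near $x_0$, contrary to weak non-planarity.

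The space $\R^m\oplus\ff_-\R^m$ is invariant under $\Ad(c)\ff$, so $\ff_-\R^m=\R^n$ by Lemma \ref{lem:irreducible}. Since $\ff_-q=0$, we deduce from \eqref{eq:onto} that
\[ [\ff_-,\ff_+]q=\ff_-\ff_+q=\R^n. \]
So the ideal $\fs=\ff_-\oplus[\ff_-,\ff_+]\oplus\ff_+$ satisfies $\fs q=\R^d$ for every nonzero $q\in\R^n$. As it is generated by $\ff_\pm$, it is semisimple without compact factors.

Let $S$ be the connected group with Lie algebra $\fs$. It is normal in $cFc\inv$, and it has an open orbit in the compact connected $cFc\inv$-orbit of $\R^n$. So it is transitive on that orbit. The set $S\cdot\mathbb{P}(\R^n)$ is therefore both compact and open in $\mathbb{P}(\R^d)$, and so it is the whole space. Thus every $S$-orbit in $\R^d\setminus\{0\}$ is open, and $S$ is transitive. By Theorem \ref{thm:transitive}, $S$ is conjugate to one of the groups \eqref{eq:list}.

Conjugate $\fs$ back by $c\inv$, keeping its name. The ideal of $\ff$ complementary to $\fs$ consists of traceless elements of the commutant $\R$, $\C$ or $\HH$. It is therefore the Lie algebra of a compact group. In particular, all nilpotent and all hyperbolic elements of $\ff$ lie in $\fs$.

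Now $\fh$ is a semisimple ideal of $\ff$ containing a nonzero nilpotent element. So either $\fh=\fs$, or $\fh=\fs\oplus\mathfrak{su}(2)$ with $\fs\cong\mathfrak{sl}_{d/4}(\HH)$ and $d\geq8$. In the second case the two simple ideals of $\fh\otimes\C$ are not isomorphic, so each is Galois stable. Then $\fs$ is defined over $\Q$, and the corresponding proper $\Q$-subgroup contains all unipotent elements of $H$. This is impossible for $H\in\cH$. Hence $\fh=\fs$, which proves (1). Part (2) follows from (1) and Lemma \ref{lem:conjugate}.

For (3), note that $E_{\varphi(x)}=c(x)\inv\R^n$ is the sum of the negative eigenspaces of $\Ad(c(x)\inv)a\in\fh$. The commutant of $H$ and the space of $H$-invariant alternating forms are defined over $\Q$.

If the commutant is $\C$ or $\HH$, any nonzero traceless rational element $J$ of it gives (E1). If $H\neq G$ is conjugate to $\Sp_d(\R)$, it preserves a rational structure $\omega$. Then the spectrum of $a$ is symmetric and each $E_{\varphi(x)}$ is isotropic, which gives (E2). If $H$ is conjugate to $\Spin(9,1)$, then $a$ has only two eigenvalues, and (E3) holds.
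\end{proof}

Keep the notation of the proposition. We have
\begin{equation}\label{eq:factor}
e^{ta}u(\varphi(x))=g_t\,c(x)\exp\big(t\Ad(c(x)\inv)a\big),\qquad g_t\to1\text{ as }t\to\infty,
\end{equation}
and the last factor lies in $H$. By Chevalley's theorem, $H$ is the stabilizer of a vector $v_H$ in some representation $V$. By \eqref{eq:factor}, $c(x)v_H$ is the $V^0(a)$-component of $u(\varphi(x))v_H$. So $c(x)v_H$ is analytic in $x$, and $c(x)H$ is continuous in $x$. Put
\[ X_x:=c(x)H\Gamma/\Gamma. \]
This is a closed connected submanifold of $X$. By \eqref{eq:factor}, the distance from $e^{ta}u(\varphi(x))\Gamma$ to $X_x$ tends to zero, for a metric induced by a right invariant metric on $G$.

\subsection{Critical lattices}
For $0<\epsilon\leq1$, let $\cK_\epsilon\subset X$ be the compact set of lattices with no nonzero point in $(-\epsilon,\epsilon)^d$. The system \eqref{eq:system} has no nonzero integer solution exactly when $e^au(Y)\Gamma\in\cK_\epsilon$. The sets $\cK_\epsilon$ with $\epsilon<1$ are neighborhoods of $\cK_1$, and they decrease to $\cK_1$. Consequently,
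\begin{equation}\label{eq:dani}
Y\notin\DI(a)\iff e^{ta}u(Y)\Gamma\text{ has an accumulation point in }\cK_1\text{ as }t\to\infty.
\end{equation}

For an ordering $\prec$ of the coordinates, let $N_\prec$ be the group of unipotent matrices which are upper triangular for $\prec$. Haj\'os's theorem \cite{Hajos} states that
\begin{equation}\label{eq:hajos}
\cK_1=\bigcup_\prec N_\prec\Gamma/\Gamma.
\end{equation}

\begin{proposition}\label{prop:split}
Let $H$ be as in Proposition \ref{prop:classification}, and not conjugate to $\Spin(9,1)$. Suppose that every rational structure fixed by $H$ is split. Then $X_x\cap\cK_1\neq\emptyset$ for all $x$.
\end{proposition}

\begin{proof}
Put $Y=\varphi(x)$ and $b=\Ad(u(Y)\inv)a_0$. The eigenspaces of $b$ are $\R^m$ and $E_Y$.

Both eigenspaces are invariant under each rational structure $J$ fixed by $H$. These structures span the traceless part of the commutant of $H$, so $b$ commutes with the whole commutant. Both eigenspaces are also isotropic for each rational structure $\omega$ fixed by $H$. If there is such an $\omega$, then $m=n$ and $b$ annihilates $\omega$.

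For each of the first five groups in \eqref{eq:list}, these conditions force $b$ to lie in the sum of $\fh$ and the traceless part of the commutant. So $b$ annihilates $p_H$, and $b\in\fh$ by Proposition \ref{prop:classification}(1). In other words, $u(Y)v_H\in V^0(a_0)$.

Since $a$ commutes with $a_0$, the limit $c(x)v_H=\lim e^{ta}u(Y)v_H$ also lies in $V^0(a_0)$. Write $c(x)=u_1u_2u(Y)$, where $u_1\in U^-(a_0)$, and $u_2\in U^-(a)$ commutes with $a_0$. Comparing $V^0(a_0)$-components gives $c(x)v_H=u_2u(Y)v_H$. Hence $u_2u(Y)\Gamma\in X_x$.

Order the coordinates so that the first $m$ precede the last $n$, and so that the entries of $a$ are nondecreasing within each of these two blocks. Then $u_2u(Y)\in N_\prec$, and the proposition follows from \eqref{eq:hajos}.
\end{proof}

Call an analytic vector valued function on $\Omega$ \emph{free} if no nonzero linear functional of it is constant.

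\begin{lemma}\label{lem:pivot}
Let $Q(x)$ be an analytic $N\times N$ matrix. Suppose that each column is constant or free, and that at least one column is free. Then for almost every $x$ there are no orderings $\prec,\prec'$ and matrices $g_1\in N_\prec$, $g_2\in N_{\prec'}$ for which $g_1Q(x)g_2$ is rational.
\end{lemma}

\begin{proof}
There are finitely many orderings. After relabelling rows and columns, we may assume that both are the standard one.

Let $Q_l$ be the first free column, and let $E$ be the span of the earlier, constant columns. Put $F_i=\mathrm{span}(e_1,\dots,e_i)$, and let $i$ be the largest index with $F_{i-1}+E\neq\R^N$. Then $F_{i-1}+E$ is the kernel of a functional $\eta$ with $\eta(e_i)=1$. This functional does not depend on $x$.

Suppose that $g_1Q(x)g_2$ is rational. Its first $l-1$ columns span $g_1E$. So $\eta g_1\inv$ has the rational kernel $F_{i-1}+g_1E$. It takes the value $1$ at $e_i$, and is therefore a rational functional. Applying it to the $l$-th column of $g_1Q(x)g_2$ gives $\eta(Q_l(x))\in\Q$. Since $\eta(Q_l)$ is analytic and nonconstant, this happens only on a null set.
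\end{proof}

\begin{proposition}\label{prop:nonsplit}
If a non-split rational structure $\tau$ is $a$-bounded along $\varphi$, then $\varphi(x)\in\DI(a)$ for almost every $x$.
\end{proposition}

\begin{proof}
Scale $\tau$ so that its matrix is integral. For $Y=\varphi(x)$, put $\tau_Y=\lim_{t\to\infty}e^{ta}u(Y)\tau$. This matrix is invertible, because $G$ preserves determinants.

Suppose that $Y\notin\DI(a)$. By \eqref{eq:dani} and \eqref{eq:hajos}, there are $t_k\to\infty$ and $\gamma_k\in\Gamma$ such that $e^{t_ka}u(Y)\gamma_k$ converges to an element $g$ of some $N_\prec$. The integral matrices $\gamma_k\inv\tau$ then converge to $g\inv\cdot\tau_Y$. Therefore
\begin{equation}\label{eq:integral}
g\inv\tau_Yg\ \text{ is integral if }\tau=J,\qquad g^T\tau_Yg\ \text{ is integral if }\tau=\omega.
\end{equation}
Note that $g^T$ is upper triangular for the reversed ordering.

Fix orderings of the rows and of the columns. By the Bruhat decomposition, every invertible matrix equals $g_1wg_2$, with $g_1,g_2$ unipotent and upper triangular for these orderings, and with a unique monomial matrix $w$. If the matrix is rational, so is $w$. Thus \eqref{eq:integral} shows that the monomial part of $\tau_Y$ is rational.

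The matrix $\tau_Y$ is a direct sum of square blocks. If $\tau=J$, it preserves each eigenspace of $a$. If $\tau=\omega$, it pairs eigenspaces with opposite eigenvalues. By uniqueness, its monomial part is the direct sum of the monomial parts of the blocks, taken for the induced orderings. So each block has a rational monomial part.

It remains to find a block to which Lemma \ref{lem:pivot} applies. Let $E_\pm$ be the extreme eigenspaces of $a$, as in Lemma \ref{lem:perturb}.

\emph{Case 1: $\tau=J=\left[\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right]$ with $C\neq0$.} The upper left $m\times m$ block of $u(Y)Ju(Y)\inv$ is $A+YC$. By Lemma \ref{lem:nonplanar}(1), its $l$-th column is constant if $Ce_l=0$, and free otherwise. Conjugation by $e^{ta}$ multiplies the $(i,l)$ entry by $e^{t(r_i-r_l)}$. So boundedness forces $r_l=\max r_i$ whenever $Ce_l\neq0$. The block of $\tau_Y$ on $E_+$ therefore has a free column, and all its columns are constant or free.

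\emph{Case 2: $\tau=\omega=\left[\begin{smallmatrix}A&B\\-B^T&D\end{smallmatrix}\right]$ with $A\neq0$.} Since $\tau_Y$ is nondegenerate, $\max r_i=\max s_j$. The lower left $n\times m$ block of $u(Y)\omega$ is $-(Y^TA+B^T)$. Its $l$-th column is constant if $Ae_l=0$, and free otherwise. The action of $e^{ta}$ multiplies its $(j,l)$ entry by $e^{t(s_j-r_l)}$. So boundedness forces $r_l=\max r_i$ whenever $Ae_l\neq0$. The block of $\tau_Y$ pairing $E_-$ with $E_+$ therefore has a free column, and all its columns are constant or free.

In both cases Lemma \ref{lem:pivot} shows that $\{x:\varphi(x)\notin\DI(a)\}$ is null.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of the limit formulas in Theorems \ref{thm:equidistribution} and \ref{thm:limit}]
For Theorem \ref{thm:limit}, choose $H\in\cH$ of least dimension such that $p_H$ is $a$-bounded along $\varphi$. Such a group exists, since $p_G$ is fixed by $G$. Proposition \ref{prop:classification} and \eqref{eq:factor} give the first assertions of the theorem. Let $a_k=t_ka$, where $t_k\to\infty$ is arbitrary.

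For Theorem \ref{thm:equidistribution}, put $H=G$ and $c(x)=1$. By Proposition \ref{prop:classification}(3), no proper $L\in\cH$ has $p_L$ $a_0$-bounded along $\varphi$.

In both cases we must show that
\begin{equation}\label{eq:goal}
\int_\Omega f(e^{a_k}u(\varphi(x))\Gamma)\rho(x)\dd x\longrightarrow\int_\Omega\Big(\int_Xf\dd(c(x)\mu_H)\Big)\rho(x)\dd x.
\end{equation}

\emph{Curves.} Suppose first that $\Omega$ is an interval. It suffices to prove \eqref{eq:goal} along a subsequence of any given subsequence, so we may use the setting of \S\ref{subsec:invariance}. Let $\nu$ be a limit of $(\nu_k)$, written as in \eqref{eq:disintegration}.

Let $L\in\cH$ with $\dim L<\dim H$. Then $\nu(I\times\pi(N^*(L)))=0$. For Theorem \ref{thm:limit} this follows from Proposition \ref{prop:linear} and the choice of $H$. For Theorem \ref{thm:equidistribution} it follows from Proposition \ref{prop:linear} and Corollary \ref{cor:perturb}. By Theorem \ref{thm:ratner}, for almost every $x$, almost every ergodic component of $\nu_x$ has the form $g\mu_L$ with $\dim L\geq\dim H$.

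On the other hand, $\nu$ is supported on the closed set $\{(x,\Lambda):\Lambda\in z(x)X_x\}$. This is trivial if $H=G$, and otherwise follows from \eqref{eq:factor} and dominated convergence. So the closed orbit $gL\Gamma/\Gamma$ lies in the connected manifold $z(x)X_x$, whose dimension is $\dim H$. The two orbits must be equal, and so are their homogeneous measures. Hence $\nu_x=z(x)c(x)\mu_H$ for almost every $x$.

Test this against $F(x,\Lambda)=\rho(x)f(z(x)\inv\Lambda)$. We obtain \eqref{eq:goal} for every $\rho$ which is continuous on $I$ and zero elsewhere. The intervals $I$ cover $\Omega$ up to a discrete set, so such functions span a dense subspace of $L^1(\Omega)$. Since $f$ is bounded, \eqref{eq:goal} holds for all $\rho$.

\emph{Manifolds.} In general, let $\sigma$ be given by Lemma \ref{lem:fibering}. Fix the weight $a$ of Theorem \ref{thm:limit}, or the weight $a_0$ in the case of Theorem \ref{thm:equidistribution}. If $p_L$ is not bounded along $\varphi$ for this weight, then it is not bounded along any curve through a generic point. As $\cH$ is countable, for almost every $x$ the curve $\tau\mapsto\varphi(x+\sigma(\tau))$ is weakly non-planar and has the same bounded vectors $p_L$ as $\varphi$. So \eqref{eq:goal} holds for this curve, with the same group $H$.

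Let $\rho\in C_c(\Omega)$, and let $F_k$ be the integrand on the left of \eqref{eq:goal}, extended by zero to $\R^\ell$. For small $\delta>0$,
\[ \int F_k(x)\dd x=\int\frac1\delta\int_0^\delta F_k(x+\sigma(\tau))\dd\tau\dd x. \]
The case of curves and dominated convergence give \eqref{eq:goal} for this $\rho$. It extends to $L^1(\Omega)$ by density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dirichlet} and of the last assertion of Theorem \ref{thm:equidistribution}]
Suppose that \eqref{eq:goal} holds and that $X_x\cap\cK_1\neq\emptyset$ for all $x$. Given $\epsilon<1$, choose $f\geq0$ in $C_c(X)$ which is supported in $\cK_\epsilon$ and positive on $\cK_1$. Then $\int f\dd(c(x)\mu_H)>0$ for every $x$.

Let $S\subset\Omega$ be a bounded measurable set such that $e^{a_k}u(\varphi(x))\Gamma\notin\cK_\epsilon$ for all $x\in S$ and all $k\geq k_0$. Taking $\rho=1_S$ in \eqref{eq:goal} shows that $|S|=0$. Countably many choices of $\epsilon$, $k_0$ and $S$ suffice. For $H=G$ this proves the last assertion of Theorem \ref{thm:equidistribution}. For $a_k=ka$ and $H$ as in Theorem \ref{thm:limit}, it proves:
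\begin{equation}\label{eq:null}
\text{if }X_x\cap\cK_1\neq\emptyset\text{ for all }x,\text{ then }\varphi\inv(\DI(a))\text{ is null.}
\end{equation}

By \eqref{eq:hajos}, $X_x$ meets $\cK_1$ exactly when $c(x)v_H\in N_\prec\gamma v_H$ for some ordering $\prec$ and some $\gamma\in\Gamma$. Orbits of real unipotent algebraic groups are real algebraic sets, and $c(x)v_H$ is analytic in $x$. So each of these countably many conditions holds either for all $x$ or only on a null set.

If one of them holds for all $x$, then \eqref{eq:null} applies. Otherwise $X_x\cap\cK_1=\emptyset$ for almost every $x$. All accumulation points of $e^{ta}u(\varphi(x))\Gamma$ lie in $X_x$, so $\varphi(x)\in\DI(a)$ for such $x$, by \eqref{eq:dani}. This proves the zero--one law. It also gives a criterion valid in every case: $\varphi\inv(\DI(a))$ is conull if and only if some $X_x$ contains no critical lattice.

Part (1) of Theorem \ref{thm:dirichlet} is Proposition \ref{prop:nonsplit}. For part (2), every rational structure fixed by $H$ is $a$-bounded along $\varphi$ by \eqref{eq:factor}, and is therefore split. If $H$ is not conjugate to $\Spin(9,1)$, we conclude by Proposition \ref{prop:split} and \eqref{eq:null}. If it is, Proposition \ref{prop:classification}(3) shows that we are in the excluded case.
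\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:example}]
Let $m=n=2l$. Let $A$ be the standard symplectic matrix, so that $\Sp_{2l}(\R)=\{Y:Y^TAY=A\}$, and put $\omega=\diag(A,-A)$. The spaces $E_Y$ with $Y\in\Sp_{2l}(\R)$ form an open subset of the Lagrangian Grassmannian of $\omega$.

Fix a Lagrangian $E_0$ and an $m$-dimensional space $E$. The symplectic group $S$ of $\omega$ is transitive on $\mathbb{P}(\R^d)$. So the set
\[ \{(g,y)\in S\times\mathbb{P}(E_0):gy\in\mathbb{P}(E)\} \]
has dimension $\dim S+(n-1)-n<\dim S$. Thus $gE_0\cap E=0$ for almost every $g\in S$. This proves weak non-planarity.

Now let $Y\in\Sp_{2l}(\R)$ with $Y\notin\DI(a_0)$. The limit of $e^{ta_0}u(Y)\omega$ is
\[ \omega_Y=\begin{bmatrix}0&-AY\\-Y^TA&0\end{bmatrix}. \]
As in \eqref{eq:integral}, $g^T\omega_Yg$ is integral for some ordering $\prec$ and some $g\in N_\prec$. Let $i$ be the first index for $\prec$, and let $j$ be the first index in the block not containing $i$. Then $ge_i=e_i$, and $ge_j-e_j$ lies in the block containing $i$. Hence
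\[ \omega_Y(e_i,e_j)=\omega_Y(ge_i,ge_j)\in\Z. \]
Up to sign, this number is an entry of $Y$.
\end{proof}

\end{document}
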